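\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{AH}{The Alternative Hypothesis (AH)}
\newtheorem*{QRH}{The Quasi-Riemann Hypothesis (QRH)}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Gaps below half the average spacing]{Gaps Below Half the Average Spacing and the Alternative Hypothesis for Zeros of the Riemann Zeta-Function}
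\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2026, Bondarenko and Heap, and Durkan and Pearce-Crump, proved that normalized gaps between zeros of the Riemann zeta-function are infinitely often less than $1/2+\varepsilon$. This is still consistent with the Alternative Hypothesis. In this paper we use a zero-free half-plane for Dirichlet $L$-functions to show that, for every large $T$, the interval $[T,2T]$ contains a normalized gap of at most $1/2-c(\log\log T)^2/\log T$. The Alternative Hypothesis with distinct ordinates is therefore false if its error term is $o((\log\log T)^2/\log T)$. The main tool is a mean value theorem for M\"obius Dirichlet polynomials over sets defined by the values of $p^{it}$ at small primes, in which the loss of length depends only on the measure of the set.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Alternative Hypothesis asserts that the gaps between zeros of the Riemann zeta-function are close to multiples of half the average gap. It goes back to Heath-Brown, who observed that Landau-Siegel zeros would force this behavior over long ranges; see also Conrey and Iwaniec \cite{CI02}. It is expected to be false, and the problem behind the work of Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh \cite{BGST25} is to find a contradiction. Lagarias and Rodgers \cite{LR20} showed that the known band-limited correlations of the zeros cannot supply one.

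We state our results on zeros in this section, and the estimates behind them in Section \ref{sec2}. Let $0<\gamma_1\le\gamma_2\le\cdots$ be the ordinates of the zeros of $\zeta(s)$ in the upper half-plane, listed with multiplicity, and put $\widetilde\gamma=\frac{\gamma}{2\pi}\log\gamma$. Half of the average gap at height $T$ is asymptotic to $\pi/\log T$. The following formulation is due to Baluyot \cite{Bal16} and is the one used in \cite{BGST25}.

\begin{AH}
There are integers $k_n\ge0$ and a positive function $\psi$, with $\psi(\gamma)\to\infty$ and $\psi(\gamma)=o(\log\gamma)$, such that
\begin{equation}\label{AH}
\widetilde\gamma_{n+1}-\widetilde\gamma_n=\tfrac12k_n+O\big((\gamma_{n+1}-\gamma_n)\psi(\gamma_n)\big)\qquad(n\ge1).
\end{equation}
\end{AH}

For large $n$, the value $k_n=0$ occurs exactly when $\gamma_{n+1}=\gamma_n$. In Heath-Brown's original picture the zeros are simple and on the critical line, so that $k_n\ge1$.

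The natural way to contradict that picture is to find normalized gaps below $1/2$. Assuming the Riemann Hypothesis (RH), Montgomery and Odlyzko \cite{MO84} found infinitely many below $0.5179$, and after several refinements Inoue \cite{Ino26} reached $0.50895$. Recently Bondarenko and Heap \cite{BH26b} on RH, and independently Durkan and Pearce-Crump \cite{DP26} unconditionally, reached $1/2+\varepsilon$ for every $\varepsilon>0$. To our knowledge, the literature contains gaps below $1/2$ only under further assumptions, such as the existence of Landau-Siegel zeros \cite{BH26a}. We use an assumption of the opposite kind.

\begin{QRH}
There is a constant $\vartheta<1$ such that no Dirichlet $L$-function has a zero with $\re s>\vartheta$.
\end{QRH}

This statement, with $\vartheta=7/8$, is proved in the recent preprint \cite{OAI26a}. We keep it as a named hypothesis to show where it is used. With that preprint, the first assertion of our main theorem is unconditional.

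\begin{theorem}\label{thm1}
Assume QRH. There is an absolute constant $c>0$ such that, for every sufficiently large $T$, there is an $n$ with $T\le\gamma_n\le\gamma_{n+1}\le2T$ and
\begin{equation}\label{gap}
\gamma_{n+1}-\gamma_n\le\frac{\pi}{\log T+c(\log\log T)^2}.
\end{equation}
If RH also holds, then the number of such $n$ is $\gg_\varepsilon T^{1-\varepsilon}$ for every $\varepsilon>0$.
\end{theorem}

\begin{corollary}\label{cor1}
Assume QRH, and let $\psi(\gamma)=o((\log\log\gamma)^2)$. Then AH cannot hold with $k_n\ge1$ for all large $n$. On RH, this remains impossible if, for some fixed $\varepsilon>0$, we exempt $O(T^{1-\varepsilon})$ of the ordinates up to height $T$.
\end{corollary}

\begin{remark}
These results fall short of a full disproof of AH. They do not cover larger functions $\psi$, and they do not show that $\liminf(\widetilde\gamma_{n+1}-\widetilde\gamma_n)<1/2$. As in the earlier work quoted above, the gap in \eqref{gap} may be zero. If $k_n=0$ is allowed, our conclusion is that AH with such a $\psi$ forces a repeated ordinate in every $[T,2T]$ with $T$ large.
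\end{remark}

\begin{remark}
The following heuristic, which we do not use, explains why Dirichlet $L$-functions enter. An exceptional character $\chi$ of conductor $q$ should place the zeros on a lattice of spacing about $\pi/(\log T+\frac12\log q)$, as long as $\log T$ is at most a small power of $1/L(1,\chi)$. A saving of $A\log\log T$ in \eqref{gap}, for every $A$, thus corresponds to Siegel's bound for $L(1,\chi)$. Theorem \ref{thm1} lies beyond this point, in the range where Landau-Siegel zeros would be an obstruction.
\end{remark}

\section{Detailed Description of the Main Results}\label{sec2}

Throughout, $T$ is large, implied constants may depend on $\vartheta$, and
\[
\LL=\log T,\qquad y=\LL^{1/40},\qquad V=\exp(\LL^{1/10}),\qquad t_0=\tfrac32T,\qquad\sigma_0=\tfrac12+\LL^{-3}.
\]
Let $\cR$ be the set of positive integers with no prime factor $p\le y$. Let $\cP$ be the set of primes in $(\exp(\LL^{1/5}),\exp(\LL^{2/5})]$, and let $\omega_\cP(n)$ count the primes of $\cP$ that divide $n$. We write $e(x)=e^{2\pi ix}$, and use the Gaussian weight
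\[
\Phi_U(t)=\frac{e^{-t^2/U^2}}{U\sqrt\pi},\qquad\text{for which}\qquad\int_\R\Phi_U(t)e^{-itv}\,dt=e^{-U^2v^2/4}.
\]

We start from the idea of Bondarenko and Heap \cite{BH26b} that the absence of small gaps confines the quotient
\[
G(s)=\frac{\zeta(s)}{\zeta(s+ih)}
\]
to a half-plane. As observed in \cite{DP26}, RH is not needed for this. We require a local version.

\begin{lem}\label{lemG}
Let $\LL^3\le K\le e^y$, $0<h\le\pi/\LL$ and $\theta_0=\frac h2\log\frac{t_0}{2\pi}$. Suppose that $|\tau-t_0|\le T\LL/K$, and that the ordinates in $[\tau-K,\tau+K]$, listed with multiplicity, are more than $h$ apart. Then $G$ is holomorphic in the rectangle $\sigma_0\le\re s\le2$, $|\im s-\tau|\le\LL^2$, and there
\[
|G(s)|\le\LL^{O(1)},\qquad\im\big(e^{-i\theta_0}G(s)\big)\le\LL^{O(1)}K^{-1}.
\]
\end{lem}

Testing this against a M\"obius polynomial of length $X<T$, as in \cite{BH26b}, gives gaps of size about $\pi/(\frac12\log T+\frac12\log X)$. We shall work on a set of $t$ where the primes $p\le y$ raise the local density of zeros. This adds a quantity $\Delta$ to the denominator. The difficulty is that a weight detecting such a set involves rational frequencies of large height. The classical mean value theorem would oblige us to shorten $X$ by that height, which costs more than we gain.

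Let $\TT$ be the torus of points $z=(z_p)_{p\le y}$ with $|z_p|=1$, with Haar probability measure, and let $z(t)=(p^{-it})_{p\le y}$. We index the coefficients of a trigonometric polynomial $W$ on $\TT$ by the positive rationals $q$ composed of primes $p\le y$, so that
\[
W(z(t))=\sum_qw(q)q^{-it},\qquad w(1)=\int_\TT W(z)\,dz.
\]
Our second theorem removes the dependence on the height of $q$.

\begin{theorem}\label{thm2}
Assume QRH. Let $\LL^3\le K\le e^y$, and put $U=T/K$, $X=T/K^2$ and $X_0=TV^{-1/4}$. For $j=1,2$ let
\[
A_j(t)=\sum_{n}a_j(n)n^{-1/2-it},
\]
where $a_j$ is supported on $\cR\cap[1,X]$ and the following conditions hold.
\begin{enumerate}[label={(\alph*)}]
\item For $n\in\cR$ we have $a_1(n)=a_0(n)+\mu(n)\eta(n)\1_{\omega_\cP(n)\ge1}$. Here $|a_0(n)|\le\1_{n\le3X_0}$, and $\eta:(0,\infty)\to[0,1]$ is supported in $[X_0,X]$ and satisfies $|\eta(x)-\eta(x')|\le2|\log(x/x')|$.
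\item We have $|a_2(n)|\le1$, and for all $x$, $a$ and $r\le\exp(\LL^{1/5})$,
\[
\Big|\sum_{n\le x,\ n\equiv a\ (r)}a_2(n)\Big|\le T\exp(-\LL^{1/4}).
\]
\end{enumerate}
Then for every trigonometric polynomial $W$ on $\TT$ of degree at most $2y$ in each variable, with $|W|\le1$,
\[
\int_\R\Phi_U(t-t_0)W(z(t))A_2(t)\overline{A_1(t)}\,dt=w(1)\sum_n\frac{a_2(n)\overline{a_1(n)}}{n}+O(\LL^2K^{-1/8}).
\]
\end{theorem}

Thus, at the price of shortening the polynomials by $K^2$, we may restrict $t$ to a set of relative measure $K^{-1/10}$. The next lemma shows that such a set can gain more than this price.

\begin{lem}\label{lemW}
There are a number $K$ with $\log K\asymp(\log\LL)^2$ and a trigonometric polynomial $W$ on $\TT$, of degree at most $1$ in each variable, with the following properties. We have $0\le W\le1$ and $w(1)\ge\frac14K^{-1/10}$, the coefficient $w(q)$ vanishes unless $y^{-2}<q<y^2$, and
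\begin{equation}\label{Delta}
\Delta:=-\frac1{w(1)}\re\int_\TT W(z)\sum_{p\le y}\frac{z_p\log p}{p^{\sigma_0}}\,dz\ \ge\ 2\log K.
\end{equation}
\end{lem}

To prove Theorem \ref{thm2} we multiply the variables by integers composed of primes $p\le y$. The off-diagonal terms then form a matrix which is banded, almost periodic, and has small rows. Our last theorem is a bilinear estimate for vectors in the range of any such matrix. Matrices are indexed by $\Z$, and $\|\cdot\|$ denotes the norm of a vector in $\ell^2(\Z)$ or the operator norm.

\begin{theorem}\label{thm3}
Assume QRH. Let $Q\le V$ be a positive integer and let $1/V\le\delta\le1$. Suppose that the matrix $P$ and the vector $g$ satisfy
\begin{enumerate}[label={(\roman*)}]
\item $P(m,m')=0$ unless $T/V\le m\le TV$ and $|m-m'|\le V$;
\item $\|P\|\le1$, and $\sum_{m'}|P(m,m')|^2\le\delta$ for every $m$;
\item $|P(m+Q,m'+Q)-P(m,m')|\le V/T$ for all $m,m'$;
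\item $\|g\|\le1$, $|g(m)|\le VT^{-1/2}$ for every $m$, and for all $x$, $a$ and $r\le V^{20}$,
\[
\Big|\sum_{m\le x,\ m\equiv a\ (r)}g(m)\Big|\le T^{1/2}\exp(-\LL^{1/5}).
\]
\end{enumerate}
Let $\exp(\LL^{1/5})\le B\le\exp(\LL^{2/5})$, and let $\cB$ be the set of primes in a subinterval of $(B,2B]$. Then
\[
\sum_k\Big|\sum_{b\in\cB}b^{-1/2}(Pg)(bk)\Big|^2\ll(\LL\delta)^{1/2}.
\]
\end{theorem}

\begin{remark}
Several ideas here have a history. Resonators limited by their size and not by their length were used by Bondarenko and Seip \cite{BS17}, who rely on positivity of the coefficients. Dilating a correlation by primes and treating the residue classes as random is the method of Tao \cite{Tao16}. It was developed through traces by Helfgott and Radziwi\l\l\ \cite{HR21} and Pilatte \cite{Pil23}, and with auxiliary dilating primes in \cite{OAI26b,OAI26c}. Our bilinear reduction is of the type introduced by Daboussi and K\'atai \cite{Kat86}, with Ramar\'e's weight. The major arcs are treated in the manner of Matom\"aki and Radziwi\l\l\ \cite{MR16}. Instead of counting closed walks, we use decoupling and matrix concentration, as is done for random subdictionaries \cite{Tro08}.
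\end{remark}

We now list the results that we quote. By Perron's formula and the usual bounds for $L'/L$ and $1/L$ in a zero-free half-plane, QRH gives a constant $c_1>0$ such that, for every character $\chi$ modulo $r$, $x\ge2$ and $t\in\R$,
\begin{align}
\sum_{p\le x}\chi(p)p^{-it}\log p&\ll\frac{x}{1+|t|}+x^{1-c_1}\log^2\big(rx(2+|t|)\big),\label{primes}\\
\sum_{n\le x}\mu(n)\chi(n)&\ll rx^{1-c_1}.\label{moebius}
\end{align}
Vinogradov's estimate \cite[Chapter 25]{Dav00} states that if $|\alpha-a/q|\le q^{-2}$ and $(a,q)=1$, then
\begin{equation}\label{vino}
\sum_{p\le x}e(p\alpha)\log p\ll(xq^{-1/2}+x^{4/5}+x^{1/2}q^{1/2})\log^4x.
\end{equation}
Finally, let $H_b$ be finitely many independent random positive semidefinite $N\times N$ matrices, with $\|H_b\|\le\varrho$ and $\|\sum_b\EE H_b\|\le\varrho$. The matrix Chernoff bound \cite[Lemmas 3.4 and 5.8]{Tro12} gives $\EE\tr\exp(\varrho^{-1}\sum_bH_b)\le e^{e-1}N$. Hence, for every integer $\ell\ge1$,
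\begin{equation}\label{chernoff}
\EE\tr\Big(\sum_bH_b\Big)^\ell\le e^2N\,\ell!\,\varrho^\ell.
\end{equation}

\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor1}}

\begin{proof}[Proof of Lemma \ref{lemG}]
A zero off the critical line shares its ordinate with its reflection in that line. So all zeros with $|\gamma-\tau|\le K$ lie on the line. Let $s=\sigma+it$ with $\frac12<\sigma\le3$ and $|t-\tau|\le K/2+1$. The Hadamard product and Stirling's formula give
\[
\re\frac{\zeta'}{\zeta}(s)=\sum_{|\gamma-\tau|\le K}\frac{\sigma-\frac12}{(\sigma-\frac12)^2+(t-\gamma)^2}-\frac12\log\frac{t_0}{2\pi}+O\Big(\frac{\LL}{K}\Big).
\]
We have $\log G(s)=-i\int_0^h\frac{\zeta'}{\zeta}(s+iv)\,dv$. The intervals $[t-\gamma,t-\gamma+h]$ are disjoint, so after integration the sum over $\gamma$ lies in $[0,\pi]$. Therefore, for $|t-\tau|\le K/2$,
\begin{equation}\label{argG}
\theta_0-\pi-O(1/K)\le\arg G(s)\le\theta_0+O(1/K).
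\end{equation}
In particular the harmonic function $\arg G$ is bounded in this region. The gradient estimate for harmonic functions gives $(\log G)'(s)\ll(\sigma-\frac12)^{-1}$ in the rectangle of the lemma. Since $\log G(2+it)\ll1$, we obtain $|G|\le\LL^{O(1)}$ there. The last assertion now follows from \eqref{argG}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemW}]
Put
\[
c_p=\frac12\Big(1-\frac{\log p}{2\log y}\Big)\frac{\log p}{p^{\sigma_0}},\qquad\Lambda(z)=-\sum_{p\le y}c_p\re z_p,\qquad\nu=\sum_{p\le y}c_p^2.
\]
Then $0<c_p<1$ and $\nu\asymp(\log y)^2$. Let $\kappa=1/120$ and $K=\exp(10\kappa^2\nu)$. For $|x|\le1$, the mean of $e^{x\cos\phi}$ over $\phi$ lies between $e^{x^2/5}$ and $e^{x^2/4}$. Thus $\int e^{\kappa\Lambda}\ge e^{\kappa^2\nu/5}$ and $\int e^{2\kappa\Lambda}\le e^{\kappa^2\nu}$. By the Paley-Zygmund inequality, the set $\Omega$ on which $e^{\kappa\Lambda}\ge\frac12\int e^{\kappa\Lambda}$ has measure at least $\frac14e^{-\kappa^2\nu}=\frac14K^{-1/10}$. On $\Omega$ we have $\Lambda\ge\kappa\nu/6=2\log K$.

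Let $k(u)\ge0$ be the Fej\'er kernel with $\int_\R k(u)e^{-iuv}\,du=\max(0,1-|v|/(2\log y))$, and define
\[
W(z)=\int_\R\int_\TT\1_\Omega\big(zz'z(u)\big)\prod_{p\le y}(1+\re z_p')\,dz'\,k(u)\,du.
\]
Then $0\le W\le1$, and $w(1)$ is the measure of $\Omega$. The product restricts the degree to $1$ in each variable, and the kernel $k$ restricts $q$ to $(y^{-2},y^2)$. Finally $\int Wz_p=\frac12(1-\frac{\log p}{2\log y})\int_\Omega z_p$. So $\Delta$ is the mean of $\Lambda$ over $\Omega$, which proves \eqref{Delta}.
\end{proof}

For the rest of this section, $K$ and $W$ are those of Lemma \ref{lemW}, the numbers $U,X,X_0$ are those of Theorem \ref{thm2}, and
\[
h=\frac{\pi}{\LL+\frac12\log K},\qquad X_1=\frac{X}{2y^2}.
\]
Let $\lambda_Y(x)=\min(1,\max(0,\log(Y/x)))$ and $\eta_1=\lambda_{X_1}-\lambda_{eX_0}$. Our resonator has coefficients
\[
\alpha_1(n)=\mu(n)\1_\cR(n)\big(\lambda_{eX_0}(n)+\eta_1(n)\1_{\omega_\cP(n)\ge1}\big).
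\]
Write $G(s)=\sum_k\mathfrak g(k)k^{-s}$. The function $\mathfrak g$ is multiplicative, with $\mathfrak g(p^j)=1-p^{-ih}$ for $j\ge1$. Since $|\mathfrak g(p^j)|\le h\log p$, we have
\begin{equation}\label{gbounds}
\sum_{k\mid n}|\mathfrak g(k)|\le n^h,\qquad\sum_{k\le T}\frac{|\mathfrak g(k)|}{k}\ll1.
\end{equation}
Put $\alpha_2=(\mathfrak g\1_\cR)*\alpha_1$, and define
\[
A_j(t)=\sum_{n\le X}\frac{\alpha_j(n)}{n^{\sigma_0+it}},\qquad G_y(z)=\prod_{p\le y}\Big(1+(1-p^{-ih})\sum_{j\ge1}\frac{z_p^j}{p^{j\sigma_0}}\Big).
\]
The coefficients of $A_j$ are bounded, by \eqref{gbounds}. So the classical mean value theorem gives
\begin{equation}\label{L2}
\int_\R\Phi_U(t-t_0)|A_j(t)|^2\,dt\ll\LL.
\end{equation}

\begin{lem}\label{lemI}
Assume QRH, and let
\[
I=\int_\R\Phi_U(t-t_0)(WG_y)(z(t))A_2(t)\overline{A_1(t)}\,dt.
\]
Then $\im(e^{-i\theta_0}I)$ is positive and $\gg K^{-1/10}$.
\end{lem}

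\begin{proof}
Let $\beta=\mu\1_\cR-\alpha_1$. Comparing Euler products, we find that
\begin{equation}\label{alpha2}
\alpha_2(n)=\mu(n)n^{-ih}\1_\cR(n)-\big((\mathfrak g\1_\cR)*\beta\big)(n),\qquad\beta=\mu\1_\cR\big(1-\lambda_{X_1}+\eta_1\1_{\omega_\cP=0}\big).
\end{equation}
Note that $\beta(n)=0$ for $n\le X_0$.

We first check the hypotheses of Theorem \ref{thm2} for $a_j(n)=\alpha_j(n)n^{1/2-\sigma_0}$, after dividing $a_2$ by a constant. Condition (a) is clear. For (b), let $\mathcal S$ be any set of primes not exceeding $\exp(\LL^{2/5})$. We claim that, for $x\le T$ and $r\le\exp(\LL^{1/5})$,
\begin{equation}\label{sifted}
\sum_{\substack{n\le x,\ n\equiv a\ (r)\\ p\mid n\Rightarrow p\notin\mathcal S}}\mu(n)\ll T\exp(-\LL^{1/2}).
\end{equation}
After removing the factor $(a,r)$ from $n$ and adding its prime divisors to $\mathcal S$, we may expand in characters. The restriction of $\mu\chi$ to integers free of primes in $\mathcal S$ is the convolution of $\mu\chi$ with the restriction of $\chi$ to integers composed of such primes. With $\sigma_1=1-\LL^{-2/5}$, the bound \eqref{moebius} shows that its sum is
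\[
\ll rT^{\sigma_1}\prod_{p\in\mathcal S}(1-p^{-\sigma_1})^{-1}\ll rT\exp(-\LL^{3/5})\LL^{O(1)}.
\]
This proves \eqref{sifted}. For $n\le X$, the convolution in \eqref{alpha2} involves $\mathfrak g(k)$ only for $k\le V$. So (b) follows from \eqref{sifted} by partial summation.

Truncate each series in $G_y$ at $j\le y$. This changes $G_y$ by $O(y2^{-y/2})=O(1/K)$, and makes $WG_y$ a bounded polynomial of degree at most $2y$ in each variable. By \eqref{L2} and Theorem \ref{thm2},
\begin{equation}\label{Imain}
I=\Sigma\int_\TT WG_y\,dz+O(\LL^2K^{-1/8}),\qquad\Sigma=\sum_{n\le X_1}\frac{\alpha_1(n)\alpha_2(n)}{n^{2\sigma_0}}.
\end{equation}

Next we evaluate $\Sigma$. By the upper bound sieve, for $x\ge X_0$ there are $O(x\LL^{-1/5})$ integers $n\le x$ with $\omega_\cP(n)=0$. Hence $\sum_{n\le X_1}|\beta(n)|/n\ll1+\LL^{-1/5}\log V\ll1$. With \eqref{gbounds} and \eqref{alpha2}, this gives
\[
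\Sigma=\sum_{n\le X_1,\ n\in\cR}\frac{\mu^2(n)}{n^{1+ih}}+O(1).
\]
The squarefree elements of $\cR$ have counting function $\mathfrak cx+O(2^y\sqrt x)$, where
\[
\mathfrak c=\frac6{\pi^2}\prod_{p\le y}\Big(1+\frac1p\Big)^{-1}\asymp\frac1{\log y}.
\]
Their Dirichlet series is $\zeta(s)\zeta(2s)^{-1}\prod_{p\le y}(1+p^{-s})^{-1}$, which equals $\frac{\mathfrak c}{ih}(1+O(h\log y))$ at $s=1+ih$. By partial summation,
\begin{equation}\label{Sigma}
\Sigma=\mathfrak c\,\frac{1-X_1^{-ih}}{ih}+O(1)=\frac{2\mathfrak c}{h}\sin\Big(\frac h2\log X_1\Big)X_1^{-ih/2}+O(1).
\end{equation}
The sine tends to $1$ as $T\to\infty$.

Finally, $G_y(z)=1+ih\sum_{p\le y}\sum_{j\ge1}z_p^jp^{-j\sigma_0}\log p+O(h^2y^2)$. The terms with $j\ge2$ are orthogonal to $W$. Since $W\ge0$, the integral $\int WG_y$ has modulus $(1+o(1))w(1)$ and argument $-h\Delta+O(h^2y^2)$. After multiplication by $e^{-i\theta_0}$, the main term in \eqref{Imain} therefore has modulus $\asymp w(1)\LL/\log y$ and argument
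\[
-h\big(\LL+\Delta-\log K+O(\log y)\big)=-\pi-h\big(\Delta-\tfrac32\log K+O(\log y)\big).
\]
Here $2\log K\le\Delta\le y$, and $\log y=o(\log K)$. So its imaginary part is positive and $\gg w(1)\log K/\log y\gg K^{-1/10}$. This dominates the error in \eqref{Imain}, because $K$ exceeds every fixed power of $\LL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $U_1=(U^2-\LL^2)^{1/2}$, so that $\Phi_U=\Phi_{U_1}*\Phi_\LL$. Then $I=\int\Phi_{U_1}(\tau-t_0)I(\tau)\,d\tau$, where
\[
I(\tau)=\int_\R\Phi_\LL(t-\tau)(WG_y)(z(t))A_2(t)\overline{A_1(t)}\,dt.
\]
The range $|\tau-t_0|>U\LL$ contributes $O(1/T)$. Let $\mathcal E$ be the set of the remaining $\tau$ for which $[\tau-K,\tau+K]$ contains consecutive ordinates at distance at most $h$.

Suppose that $|\tau-t_0|\le U\LL$ and $\tau\notin\mathcal E$. We claim that
\begin{equation}\label{local}
\int_{|t-\tau|\le\LL^2}\Phi_\LL(t-\tau)W(z(t))|A_1(t)|^2G(\sigma_0+it)\,dt=I(\tau)+O(1/T).
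\end{equation}
The function $W(z(t))|A_1(t)|^2$ extends to an entire function, of size $T^{O(1)}$ for $|\im t|\le2$. By Lemma \ref{lemG} we may move the segment to $\re(\sigma_0+it)=2$ and complete it to a full line, with an error $O(T^{O(1)}e^{-\LL^2})$. We then expand $G$ and integrate term by term, to obtain
\[
\sum_{q,k,n',n}\frac{w(q)\mathfrak g(k)\alpha_2(n')\alpha_1(n)}{(kn'n)^{\sigma_0}}\Big(\frac{qkn'}{n}\Big)^{-i\tau}\exp\Big(-\frac{\LL^2}{4}\log^2\frac{qkn'}{n}\Big).
\]
Here $k$ runs over the integers composed of primes $p\le y$. The terms with $n'\le X$ give $I(\tau)$. The others have $qkn'/n\ge2kn'/X>2$ and contribute $O(1/T)$. This proves \eqref{local}.

Since $W\ge0$, Lemma \ref{lemG} and \eqref{local} show that, for these $\tau$,
\[
\im\big(e^{-i\theta_0}I(\tau)\big)\le\LL^{O(1)}K^{-1}\int_\R\Phi_\LL(t-\tau)|A_1(t)|^2\,dt+O(1/T).
\]
By \eqref{L2}, they contribute at most $\LL^{O(1)}/K$ to $\im(e^{-i\theta_0}I)$. Lemma \ref{lemI} now gives
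\begin{equation}\label{E}
\int_{\mathcal E}\Phi_{U_1}(\tau-t_0)|I(\tau)|\,d\tau\gg K^{-1/10}.
\end{equation}
So $\mathcal E$ is not empty. As $\log K\asymp(\log\LL)^2$, this proves the first assertion.

Now assume RH, and fix $\varepsilon>0$. Let $\mathcal S$ be the set of primes $p\le y$, or its union with $\cP$. For $\re s\ge\frac12+\varepsilon$ and $T/2\le\im s\le3T$ we have
\[
\frac1{\zeta(s)}\prod_{p\in\mathcal S}(1-p^{-s})^{-1}\ll_\varepsilon T^\varepsilon.
\]
Indeed, $1/\zeta(s)\ll T^{\varepsilon/2}$, and the primes $p\le y$ give a factor $\exp(O(y))$. The primes in $\cP$ give a bounded factor, by partial summation from the RH estimate $\sum_{p\le x}p^{-it}\log p\ll\sqrt x\,\LL^2$, valid for $x\le T$ and $t\asymp T$. Perron's formula, truncated at height $T/2$, and partial summation then give $A_1(t)\ll_\varepsilon T^{3\varepsilon}$ on $[T,2T]$. By Cauchy's inequality and \eqref{L2}, the left side of \eqref{E} is
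\[
\ll_\varepsilon T^{3\varepsilon}(\LL|\mathcal E|/U)^{1/2}+1/T,
\]
where $|\mathcal E|$ is the measure of $\mathcal E$. Hence $|\mathcal E|\gg_\varepsilon T^{1-7\varepsilon}$. A single gap accounts for a set of $\tau$ of measure at most $2K$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $n$ be an index supplied by Theorem \ref{thm1}. If \eqref{AH} holds for this $n$, then
\[
k_n=\frac{\gamma_{n+1}-\gamma_n}{\pi}\big(\log T+O(1+\psi(\gamma_n))\big)<1
\]
for large $T$. Both assertions follow.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Let $\phi(v)=\exp(-it_0v-U^2v^2/4)$. The integral in Theorem \ref{thm2} equals
\begin{equation}\label{expand}
\sum_q\sum_{n,n'\in\cR}w(q)\frac{a_2(n')\overline{a_1(n)}}{\sqrt{nn'}}\,\phi\Big(\log\frac{qn'}{n}\Big).
\end{equation}
If $qn'=n$, then $q=1$ and $n=n'$. These terms give the main term.

Put $E=\lceil2y\rceil$. Let $\cF$ and $\cF'$ be the sets of integers $\prod_{p\le y}p^{j_p}$ with all $j_p$ in $[E,E+E^2)$ and in $[0,2E+E^2)$, respectively. Then $|\cF'|\le e|\cF|$, and $q\cF\subset\cF'$ whenever $w(q)\ne0$. Let
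\[
Q=\prod_{p\le y}p^{3E+E^2}.
\]
Since $\log Q\ll y^3$, both $Q$ and $K$ are $V^{o(1)}$.

If $n\le3X_0$ and $qn'\ne n$, then $|\log(qn'/n)|\ge1/(6QX_0)\ge\LL/U$. So the off-diagonal terms coming from $a_0$ contribute $O(1/T)$. Let $\mathcal O$ be the sum of the other off-diagonal terms in \eqref{expand}. We must show that $\mathcal O\ll\LL^2K^{-1/8}$.

\medskip
\emph{The matrix.} Write positive integers as $m=dn$ and $m'=d'n'$, where $n,n'\in\cR$ and $d,d'$ are composed of primes $p\le y$. Let $\eta_2$ equal $1$ on $(0,X]$, vanish on $[2X,\infty)$, and be linear in $\log x$ in between. Define
\[
P_0(m,m')=\eta(n)\eta_2(n')\,w(d'/d)\,\phi\big(\log(m'/m)\big)\qquad(d\in\cF,\ d'\in\cF'),
\]
with all other entries zero. For vectors $f_1,f_2$ we have
\[
\langle P_0f_2,f_1\rangle=\int_\R\Phi_U(t-t_0)\sum_{d\in\cF,\,d'\in\cF'}w(d'/d)\Big(\sum_{n'\in\cR}\frac{\eta_2(n')f_2(d'n')}{(d'n')^{it}}\Big)\overline{\Big(\sum_{n\in\cR}\frac{\eta(n)f_1(dn)}{(dn)^{it}}\Big)}\,dt.
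\]
By Parseval's identity, the matrix $(w(d'/d))$ has norm at most $\sup|W|\le1$. Since $X\le U$, Cauchy's inequality and the classical mean value theorem give $\|P_0\|\ll1$.

Let $P_1$ keep only those entries of $P_0$ for which
\[
0<|m-m'|\le\frac{\LL}{K}\min(d,d').
\]
Every other nonzero off-diagonal entry has $|\log(m'/m)|\ge\LL/(4U)$, and so has modulus at most $e^{-\LL^2/64}$. There are $T^{O(1)}$ such entries, and the diagonal is bounded. Thus $\|P_1\|\ll1$. Define
\[
g(m')=\frac{a_2(n')}{\sqrt{n'\LL|\cF'|}}\1_{d'\in\cF'}\1_{n'>T/V},\qquad F(m)=\frac{\mu(n)\1_{\omega_\cP(n)\ge1}}{\sqrt{n|\cF|}}\1_{d\in\cF}\1_{n\le X}.
\]
The condition $n'>T/V$ holds automatically when $P_1(m,m')\ne0$, since then $n'\ge X_0/(2Q)$. Each $q$ with $w(q)\ne0$ has exactly $|\cF|$ representations as $d'/d$. Therefore
\begin{equation}\label{lift}
\mathcal O=\big(\LL|\cF'|/|\cF|\big)^{1/2}\langle P_1g,F\rangle+O(1/T).
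\end{equation}
The vector $g$ satisfies condition (iv) of Theorem \ref{thm3}. The two norm bounds are clear. For the third bound, fix $d'$. The congruence then either has no solutions or confines $n'$ to one class modulo a divisor of $r$. So (b) and partial summation bound the total by $O(Q\sqrt{VT}\exp(-\LL^{1/4}))$.

\medskip
\emph{The rows.} For $m=dn$ we have $\sum_{m'}|P_1(m,m')|^2\le\rho(n)$, where
\[
\rho(n)=\sum_q|w(q)|^2\,\#\Big\{n'\in\Z:0<|qn'-n|\le\frac{\LL}{K}\min(1,q)\Big\}.
\]
This function on $\Z$ has period $\prod_{p\le y}p^E$. Write $q=q_1/q_2$ in lowest terms. As $n$ runs over a complete set of residues modulo $q_1$ and $n'$ over $\Z$, the number $q_1n'-q_2n$ takes each integer value once. The values counted are nonzero and at most $q_1\LL/K$ in modulus. Since $\sum|w(q)|^2\le1$, the mean value of $\rho$ is at most $2\LL/K$.

Take $\delta=K^{-1/2}$. The integers with $\rho(n)>\delta$ form a periodic set of density at most $2\LL K^{-1/2}$. The sum of $1/n$ over those in $[X_0,X]$ is therefore $O(\LL^2K^{-1/2})$, and the corresponding rows contribute $O(\LL K^{-1/4})$ to $\langle P_1g,F\rangle$. Delete these rows from $P_1$, multiply by a small absolute constant, and call the result $P$. Then $P$ satisfies (i) and (ii).

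To check (iii), replace $(m,m')$ by $(m+Q,m'+Q)$. We may suppose that one of the two entries is nonzero, so that $m,m'\ge X_0/2$. For $d\in\cF'$ the integer $Q/d$ is divisible by $\prod_{p\le y}p^{E+1}$. Hence $d$, $d'$, $m-m'$ and $\rho(n)$ are unchanged. As $\phi'\ll T$, the entry changes by
\[
\ll\frac{Q}{X_0}+\frac{TQ^2}{X_0^2}\le\frac{V^{1/2+o(1)}}{T}.
\]

\medskip
\emph{The bilinear form.} For $m=dn$, put
\[
f(m)=\frac{\mu(n)}{(1+\omega_\cP(n))\sqrt{n|\cF|}}\1_{d\in\cF}\1_{n\le X},
\]
so that $\|f\|^2\ll\LL$. If $d\in\cF$, $n\le X$, and $n$ is not divisible by the square of a prime in $\cP$, then
\[
F(m)=-\sum_{b\in\cP,\ b\mid m}b^{-1/2}f(m/b).
\]
If $n$ is divisible by such a square, then $F(m)=0$ and the right side has at most one nonzero term, of modulus at most $(n|\cF|)^{-1/2}$. On the support of $Pg$, the two sides therefore differ by a vector of squared norm $\ll\LL\sum_{b\in\cP}b^{-2}\ll V^{-2}$. Split $\cP$ into $O(\LL^{2/5})$ dyadic ranges. Cauchy's inequality and Theorem \ref{thm3} give
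\[
\langle Pg,F\rangle\ll\LL^{2/5}\|f\|(\LL\delta)^{1/4}+V^{-1}\ll\LL^{3/2}K^{-1/8}.
\]
With \eqref{lift}, this proves the theorem.\qed

\section{Proof of Theorem \ref{thm3}}

Let $D_b$ be the isometry of $\ell^2(\Z)$ given by $(D_bf)(m)=\1_{b\mid m}f(m/b)$. Put
\[
u=Pg,\qquad u_b=b^{-1/2}D_bu,\qquad u_{\mathcal A}=\sum_{b\in\mathcal A}u_b\quad(\mathcal A\subset\cB).
\]
We have $\|u\|\le1$ and $\sum_{b\in\cB}1/b\le1$. A positive integer of size $T^{O(1)}$ has $O(\LL)$ prime factors, so $\|u_\cB\|^2\ll\LL$.

Let $R=2V^{17}$ and $J=\lfloor B/V^{40}\rfloor$. Let $M_r$ be the convolution operator with symbol $|J^{-1}\sum_{0\le k<J}e(kr\theta)|^2$, and define
\[
\Pi=\prod_{r\le R}(1-M_r).
\]
Then $0\le\Pi\le1$ and $1-\Pi\le\sum_{r\le R}M_r$. The entries of $\Pi$ and of each $M_r$ vanish at distance $B$ or more from the diagonal. The symbol of $\Pi$ satisfies
\begin{equation}\label{Pisymbol}
\Pi(\theta)\ll J^2\operatorname{dist}(r\theta,\Z)^2\qquad(r\le R).
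\end{equation}
Thus $\Pi$ removes the major arcs. We shall prove the following two estimates under the hypotheses of Theorem \ref{thm3}.

\begin{lem}\label{lemmajor}
We have $\langle(1-\Pi)u_\cB,u_\cB\rangle\ll1/V$.
\end{lem}

\begin{lem}\label{lemminor}
For every partition $\cB=\cB_1\sqcup\cB_2$, we have $\langle\Pi u_{\cB_1},u_{\cB_2}\rangle\ll(\LL\delta)^{1/2}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm3}]
Expand the square. The terms $b=b'$ contribute $O(\LL/B)$. For $b\ne b'$ we have $\langle u_b,u_{b'}\rangle=(bb')^{-1/2}\sum_ku(b'k)\overline{u(bk)}$. So the other terms contribute
\[
\sum_{b\ne b'}\langle u_b,u_{b'}\rangle\le\sum_{b\ne b'}\langle\Pi u_b,u_{b'}\rangle+\langle(1-\Pi)u_\cB,u_\cB\rangle,
\]
where we used $1-\Pi\ge0$. The sum on the right is four times the average of $\langle\Pi u_{\cB_1},u_{\cB_2}\rangle$ over all partitions. The two lemmas complete the proof.
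\end{proof}

\begin{proof}[Proof of Lemma \ref{lemmajor}]
Fix $r\le R$. By (i) and (iii), for each $j$ the function $m\mapsto P(m,m+j)$ has total variation $O(V^2)$ along a class modulo $Q$. We split into classes modulo $rQ$ and use (iv) and partial summation. This gives, for all $x$ and $a$,
\begin{equation}\label{uAP}
\sum_{m\le x,\ m\equiv a\ (r)}u(m)\ll V^4T^{1/2}\exp(-\LL^{1/5}).
\end{equation}

Let $f$ be the restriction of $u_\cB$ to the class $a$ modulo $r$. It is supported in $[BT/V,2BTV]$, and
\[
\widetilde f(t):=\sum_mf(m)m^{-it}=\sum_{\substack{c\ (r)\\(c,r)=1}}\Big(\sum_{\substack{b\in\cB\\b\equiv c\ (r)}}b^{-1/2-it}\Big)\Big(\sum_{cm\equiv a\ (r)}u(m)m^{-it}\Big).
\]
Put $t_1=\exp(\LL^{1/6})$ and $\epsilon=V^{-60}/T$. The sum over $b$ is always $O(\sqrt B)$. By \eqref{primes} it is $O(\sqrt B/t_1)$ for $t_1<|t|\le T^3$. For the sum over $m$, we use \eqref{uAP} and partial summation when $|t|\le t_1$, and the classical mean value theorem when $|t|>t_1$. We obtain
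\begin{align*}
\int_\R|\widetilde f(t)|^2\min\big(1,(\epsilon t)^{-2}\big)\,dt&\ll V^{O(1)}B\Big(Tt_1^3\exp(-2\LL^{1/5})+\frac1{\epsilon t_1^2}+\frac{1}{\epsilon^2T^3}\Big)\\
&\ll V^{O(1)}\frac{BT}{t_1}.
\end{align*}
Let $f_\epsilon(x)=\sum_{x<m\le xe^\epsilon}f(m)$, which vanishes for $x<BT/(2V)$. Plancherel's theorem in the variable $\log x$ gives
\begin{equation}\label{planch}
\frac1{\epsilon^2}\int_0^\infty|f_\epsilon(x)|^2\frac{dx}{x^2}\ll\frac{V^{O(1)}}{t_1}.
\end{equation}

Put $H=rJ$ and $H_0=2BV^{-59}$, so that $\epsilon n\le H_0$ on the support of $f$. The sum $\sum_{m\le n<m+H}f(n)$ differs from $\epsilon^{-1}\int_m^{m+H}f_\epsilon(x)\,dx/x$ by at most the sum of $|f(n)|$ over $[m,m+H_0]\cup[m+H,m+H+H_0]$. By Cauchy's inequality and \eqref{planch},
\[
\sum_m\Big|\sum_{m\le n<m+H}f(n)\Big|^2\ll\frac{H^2V^{O(1)}}{t_1}+H_0^2\|f\|^2.
\]
Summing over $a$ modulo $r$, we find that
\[
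\langle M_ru_\cB,u_\cB\rangle=\frac1{J^2}\sum_m\Big|\sum_{0\le k<J}u_\cB(m+kr)\Big|^2\ll\frac{V^{O(1)}}{t_1}+\frac{\LL}{V^{38}}.
\]
The lemma follows on summing over $r\le R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemminor}]
Define the positive semidefinite matrices
\[
S=PP^*,\qquad Y_b=D_bSD_b^*,\qquad Z_j=\sum_{b\in\cB_j}Y_b,\qquad\Gamma=\Pi Z_2\Pi.
\]
We have $\langle\Pi u_{\cB_1},u_{\cB_2}\rangle=\sum_{b\in\cB_2}b^{-1/2}\langle P^*D_b^*\Pi u_{\cB_1},g\rangle$. By Cauchy's inequality, it suffices to prove that
\begin{equation}\label{goal}
\langle\Gamma u_{\cB_1},u_{\cB_1}\rangle\ll\LL\delta.
\end{equation}

\emph{Reduction to a trace.} Put $N=\lceil B^2\rceil$ and $\ell=\lceil\LL^{2/5}\rceil$. For $v\in\Z$, let $\chi_v$ denote multiplication by the indicator of $(v,v+N]$. The entries of $\Gamma$ vanish at distance more than $4BV+2B$ from the diagonal, and this is less than $N$. Partition $\Z$ into intervals of length $N$, use $\Gamma\ge0$, and average over the $N$ such partitions. This gives
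\[
\langle\Gamma u_{\cB_1},u_{\cB_1}\rangle\le\frac3N\sum_{v\in\Z}\langle\Gamma\chi_vu_{\cB_1},\chi_vu_{\cB_1}\rangle.
\]
Let $C_v$ map a tuple of vectors $(f_b)_{b\in\cB_1}$ to $\chi_v\sum_bD_bPf_b$. Then $C_vC_v^*=\chi_vZ_1\chi_v$. Also $\chi_vu_{\cB_1}=C_v\mathbf g_v$, where the $b$th component of $\mathbf g_v$ is the restriction of $b^{-1/2}g$ to those $m$ with $v-N<bm\le v+2N$. By (iv),
\[
\sum_v\|\mathbf g_v\|^2\le3N,\qquad\|\mathbf g_v\|^2\le3NV^2/T.
\]
Moreover $\|C_v^*\Gamma C_v\|^\ell\le\Theta(v)$, where $\Theta(v)=\tr(\chi_vZ_1\chi_v\Gamma)^\ell$. H\"older's inequality now gives
\begin{equation}\label{holder}
\langle\Gamma u_{\cB_1},u_{\cB_1}\rangle\le9\Big(\frac{V^2}{T}\sum_v\Theta(v)\Big)^{1/\ell}.
\end{equation}
Here $\Theta(v)\ge0$, and $\Theta(v)=0$ unless $0<v\le2BTV$. Let $k_0=\lfloor\sqrt T\rfloor$. We shall show that, for every integer $v_0>0$ and an absolute constant $C$,
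\begin{equation}\label{trace}
\frac1{k_0}\sum_{0\le k<k_0}\Theta(v_0+Qk)\ll N^2(C\ell^2\delta)^\ell.
\end{equation}
This implies $\sum_v\Theta(v)\ll BTVN^2(C\ell^2\delta)^\ell$. Since $(BV^3N^2)^{1/\ell}\ll1$ and $\ell^2\ll\LL$, the bound \eqref{goal} then follows from \eqref{holder}.

\medskip
\emph{Passage to independent residue classes.} Fix $v_0$. For $b\in\cB$, let $P_b$ be the matrix that agrees with $P$ in the rows $v_0/b<m\le v_0/b+Q$ and satisfies $P_b(m+Q,m'+Q)=P_b(m,m')$. By (iii), its entries are within $O(T^{-2/5})$ of those of $P$ in the rows with $|m-v_0/b|\le Qk_0$. By periodicity, every block of $2\lceil V\rceil$ consecutive rows of $P_b$ therefore has norm at most $1+o(1)$. When the rows are partitioned into such blocks, each column meets at most two of them. Hence $\|P_b\|\le2$.

The matrix $S_b=P_bP_b^*$ satisfies $0\le S_b\le4$. Its diagonal entries are at most $\delta$, and its entries vanish at distance more than $2V$ from the diagonal. They are within $O(T^{-1/3})$ of those of $S$ when both indices are within $Qk_0$ of $v_0/b$.

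Since $b>Q$, we may define a matrix $\widetilde S_b$ by
\[
\widetilde S_b(i,i+bj)=S_b(m,m+j),\qquad\text{where }bm\equiv v_0+i\pmod Q,
\]
with all other entries zero. It acts as a copy of $S_b$ on each class modulo $b$. Given classes $\xi_b$ modulo $b$ for $b\in\cB$, let $\1_b$ be multiplication by the indicator of $\xi_b$. Put
\[
\widetilde Y_b=\1_b\widetilde S_b,\qquad\widetilde Z=\chi_0\Big(\sum_{b\in\cB_1}\widetilde Y_b\Big)\chi_0,\qquad\widetilde\Theta=\tr\Big(\widetilde Z\,\Pi\sum_{b\in\cB_2}\widetilde Y_b\,\Pi\Big)^\ell.
\]
If $v=v_0+Qk$ with $0\le k<k_0$, and $\xi_b\equiv-v\pmod b$, then
\[
Y_b(v+i,v+i')=\widetilde Y_b(i,i')+O(T^{-1/3})\qquad(|i|,|i'|\le2N).
\]
Each of $\Theta(v)$ and $\widetilde\Theta$ expands into $N^{O(\ell)}=T^{o(1)}$ products of $4\ell$ bounded entries. A product in $\widetilde\Theta$ depends on the $\xi_b$ only through a system of congruences. By the Chinese remainder theorem, the proportion of $k<k_0$ that satisfy such a system is within $1/k_0$ of its probability for independent uniform $\xi_b$. So the left side of \eqref{trace} is
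\[
\EE\widetilde\Theta+O(T^{-1/4}),
\]
where the $\xi_b$ are now independent and uniform. The error is acceptable, because $\delta^\ell\ge V^{-\ell}=T^{-o(1)}$.

\medskip
\emph{The mean.} We have $\EE\widetilde Y_b=\widetilde S_b/b$. Let $\overline S=\sum_{b\in\cB}\widetilde S_b/b$. We claim that
\begin{equation}\label{mean}
\|\Pi\overline S\Pi\|\ll\delta.
\end{equation}
The diagonal of $\overline S$ is at most $\delta$. We split the rest according to $j$, with $0<|j|\le2V$, and the classes of $i$ and $b$ modulo $Q$. There are $O(V^3)$ pieces. Each is the indicator of a class $a$ modulo $Q$ times a convolution operator with symbol
\begin{equation}\label{symbol}
\sum_{b\in\cB,\ b\equiv c\ (Q)}S_b(m_b,m_b+j)\frac{e(bj\theta)}{b}.
\end{equation}
Here $m_b$ is the integer in $(v_0/b,v_0/b+Q]$ with $cm_b\equiv v_0+a\pmod Q$. It is monotonic in $b$ and stays in one class modulo $Q$. By (i) and (iii), $S(m,m+j)$ has total variation $O(V^3)$ along that class. The same is then true of $S_b(m_b,m_b+j)$ as $b$ varies, since the errors add up to $O(BT^{-1/3})$. By partial summation and orthogonality modulo $Q$, the symbol \eqref{symbol} is
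\[
\ll V^3\max_{x,\,k\in\Z}\Big|\sum_{b\in\cB,\ b\le x}\frac{e(b\alpha_k)}{b}\Big|,\qquad\alpha_k=j\theta+\frac kQ.
\]
By Dirichlet's theorem there is a reduced fraction $a'/q$ with $q\le B/V^{15}$ and $|q\alpha_k-a'|\le V^{15}/B$. If $q>V^{15}$, the sum over $b$ is $O(V^{-7})$, by \eqref{vino}. Otherwise $r=qQ|j|$ is at most $R$ and $\operatorname{dist}(r\theta,\Z)\le V^{16}/B$, so that $\Pi(\theta)\ll V^{-48}$ by \eqref{Pisymbol}. In either case the product of \eqref{symbol} and $\Pi(\theta)$ is $O(V^{-4})$. The pieces thus contribute $O(1/V)$ in total, which proves \eqref{mean}.

\medskip
\emph{Concentration.} Condition on the classes $\xi_b$ with $b\in\cB_1$, and let
\[
\omega=1+\max_{0<i\le N}\#\{b\in\cB_1:i\equiv\xi_b\ (b)\}.
\]
Since $\widetilde Y_b\le4\cdot\1_b$, we have $\|\widetilde Z\|\le4\omega$. The matrices
\[
H_b=\widetilde Z^{1/2}\,\Pi\widetilde Y_b\Pi\,\widetilde Z^{1/2}\qquad(b\in\cB_2)
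\]
are independent, positive semidefinite and of size $N\times N$, and $\widetilde\Theta=\tr(\sum_bH_b)^\ell$. Since $\sum_{b\in\cB_2}\EE\widetilde Y_b\le\overline S$, the bound \eqref{mean} gives $\|\sum_b\EE H_b\|\ll\delta\omega$.

The key point is that each $H_b$ is small as well. Let $b\in\cB_2$. A nonzero off-diagonal entry of $\widetilde Z$ joins two integers that differ by $b'j$, where $b'\in\cB_1$ and $0<|j|\le2V$. This difference is not divisible by $b$. So $\1_b\widetilde Z\1_b$ is diagonal, and its norm is at most $\delta\omega$. Also $\1_bM_r\1_b=J^{-1}\1_b$, whence
\[
\|\1_b(1-\Pi)\|^2\le\|\1_b(1-\Pi)\1_b\|\le R/J\le\delta.
\]
It follows that
\[
\|H_b\|\le4\|\1_b\Pi\widetilde Z^{1/2}\|^2\le8\|\1_b\widetilde Z\1_b\|+8\|\1_b(1-\Pi)\|^2\|\widetilde Z\|\le40\delta\omega.
\]
By \eqref{chernoff}, the conditional expectation of $\widetilde\Theta$ is $\ll N\,\ell!\,(C\delta\omega)^\ell$. Finally,
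\[
\EE\,\omega^\ell\le\ell!\,\EE e^\omega\le\ell!\,eN\prod_{b\in\cB_1}\Big(1+\frac{e-1}{b}\Big)\ll N\,\ell!.
\]
Thus $\EE\widetilde\Theta\ll N^2(C\ell^2\delta)^\ell$. This proves \eqref{trace}, and with it the lemma.
\end{proof}

\end{document}
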